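\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Brownian sojourn along Lipschitz boundaries]{On sojourn of planar Brownian motion along Lipschitz boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{60J65, 60G17, 28A75: planar Brownian motion, sojourn sets, Lipschitz curves, rectifiability.}

\begin{abstract}
We study the sojourn of planar Brownian motion on and near a curve, simultaneously for all Lipschitz curves. Almost surely, some $C^1$ curve meets the Brownian path in a set of positive length. This answers a question recorded by M\"orters and Peres. We also find the critical smoothness: curves whose tangent has modulus of continuity $(\log 1/r)^{-a}$ can do this if $a<1/2$ and cannot if $a>1/2$. At large scales, the maximal time spent before $T$ within distance $t^\gamma$ of a $1$-Lipschitz graph is $T^{1/2+\gamma}(\log T)^{3/2+o(1)}$, for $0\le\gamma<1/2$.
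\end{abstract}

\maketitle

\section{Introduction}

Let $B=(B^1,B^2)$ be a standard planar Brownian motion started at the origin. For $f:\R\to\R$ and $\gamma\in[0,1/2)$, we are interested in the sets
\[
E_\gamma(f)=\{t\ge0:|B^2_t-f(B^1_t)|\le t^\gamma\},\qquad
\mathcal Z_f=\{t\ge0:B^2_t=f(B^1_t)\}.
\]
Thus $E_\gamma(f)$ is the sojourn set of the linear Brownian motion $B^2$ inside a two-sided moving boundary centred at $f(B^1_t)$.

Seuret and Yang \cite{SY} studied these sets for constant $f$. They proved that $E_\gamma(0)$ has logarithmic density $1/2+\gamma$ and macroscopic Hausdorff dimension $1/2$, and that all the level sets of $B^2$ have this dimension simultaneously. In this sense there is no exceptional level. We ask whether there are exceptional \emph{curves}, when $f$ is a Lipschitz function that may be chosen after looking at the path. The question has two sides.

\medskip
\noindent$\bullet$ \emph{Small scales.} The image of $\mathcal Z_f$ under $B$ is the intersection of the path with the graph $\Gamma_f$. By Kaufman's theorem \cite{Kau}, $\mathcal Z_f$ has Hausdorff dimension at most $1/2$ for all Lipschitz $f$ at once, so one has to look at a finer quantity, the length $\cH^1$ of the intersection. For a fixed $f$ this length is zero, because points are polar. Pemantle \cite{Pem} proved that the path contains no line segment. Whether some Lipschitz curve meets the path in a set of positive length is one of the questions in the list of open problems in \cite{MP}. To our knowledge it has remained open.

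\medskip
\noindent$\bullet$ \emph{Large scales.} Let $|\cdot|$ denote Lebesgue measure. Since Brownian local times are bounded, $|E_\gamma(f)\cap[0,T]|$ is at most of order $T^{1/2+\gamma}$, uniformly over constant $f$. One would like to know how much a curved boundary can add to this.

\medskip
There are several related lines of work. The results of \cite{SY} were extended to fractional Brownian motion in \cite{NPS,Daw}. Local times of Brownian motion on families of curves were studied by Bass and Khoshnevisan \cite{BK}. For linear Brownian motion and space-time curves, Bass and Burdzy \cite{BB} showed that the supremum of the local times over the unit ball of the $a$-H\"older functions is finite for $a>1/2$ and infinite for $a<1/2$. Dimension bounds for the sets on which Brownian motion agrees with a regular function are in \cite{BP,ABMP}. The planar path contains simple curves of dimension $5/4$ by Zhan \cite{Zhan}.

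\medskip
Our first theorem answers the question on length and locates the smoothness at which the answer changes. For $f\in C^1(\R)$ put $\omega_f(r)=\sup\{|f'(x)-f'(y)|:|x-y|\le r\}$.

\begin{theorem}\label{main}
The following two statements hold almost surely.
\begin{enumerate}
\item[(i)] Every $f\in C^1(\R)$ with $\omega_f(r)=o\big((\log\frac1r)^{-1/2}\big)$ as $r\to0$ satisfies
\[
\cH^1\big(\Gamma_f\cap B[0,\infty)\big)=0 .
\]
\item[(ii)] There is $f\in C^1(\R)$ with $|f'|\le1$ and $\omega_f(r)=O\big((\log\frac1r)^{-1/2}(\log\log\frac1r)^6\big)$ such that
\[
\cH^1\big(\Gamma_f\cap B[0,1]\big)>0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}\
\begin{itemize}
\item By (ii), the planar Brownian path is not purely $1$-unrectifiable. By the Lebesgue density theorem, it covers an arbitrarily large proportion of the length of a suitable $C^1$ arc.
\item Part (i) extends Pemantle's theorem from straight lines to a class that contains all $C^{1,a}$ curves and all Dini-smooth curves.
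\item Here is the heuristic behind the exponent. Around a point, the square root of the occupation density at scale $e^{-k}$ behaves like a Brownian motion in $k$, with a negative drift, absorbed at $0$. The point is on the path if there is no absorption. Bending a curve by an angle $\delta_k$ at that scale, in the better of two directions, adds a drift of order $\sqrt{\delta_k}$. This beats the diffusive fluctuations if $\delta_k$ is slightly larger than $1/k$. The remaining variation of the tangent is then about $(\sum_{j\ge k}\delta_j^2)^{1/2}\approx k^{-1/2}$.
\end{itemize}
\end{remark}

Our second theorem concerns large scales. Let
\[
S_\gamma(T)=\sup\big\{|E_\gamma(f)\cap[0,T]|:\ f\text{ is $1$-Lipschitz}\big\}.
\]

\begin{theorem}\label{main2}
For every $\gamma\in[0,1/2)$,
\[
S_\gamma(T)=T^{1/2+\gamma}(\log T)^{3/2+o(1)}\quad\text{in probability, as }T\to\infty .
\]
Moreover, $S_\gamma(T)/\big(T^{1/2+\gamma}(\log T)^{3/2}\big)$ is bounded in probability.
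\end{theorem}

The balance between a gain $\sqrt\delta$ and a cost $\delta^2$ at each scale goes back to the matching theorem of Leighton and Shor \cite{LS}, and our coding of Lipschitz functions is inspired by Talagrand's treatment of it \cite{Tal}. Curves built by successive local choices in a Gaussian environment appear in \cite{DG,DW,OPW}. Counting excursions across annuli is the method of Ray \cite{Ray} and of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}. What has to be added here is a way of bending the curve that leaves the finer scales of the path unexplored, so that the gain can be followed at a typical point. For the upper bounds we need a matching estimate, uniform over all curves.

\medskip
Section \ref{sec:prel} collects estimates on excursions and on Lipschitz functions. Sections \ref{sec:main} and \ref{sec:main2} contain the proofs of Theorems \ref{main} and \ref{main2}.

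\section{Preliminaries}\label{sec:prel}

The letters $c,C$ stand for positive constants that may differ between occurrences, and $a\asymp b$ means $ca\le b\le Ca$. The midpoint of an interval $I$ is $x_I$.

\subsection{Excursions}
In this section $B$ is stopped on leaving a large disc, whose interior contains all the other discs under consideration. Put $L(g)=\int g(B_t)\,dt$.

A \emph{cell} is a pair $Q=(d,D)$ of concentric closed discs with $d\subset D$. We assume that $B$ starts outside $D$. The \emph{excursions} of $Q$ are the successive pieces of the path that begin on hitting $d$ and end at the next visit to $\partial D$. Their number is $N_Q$. The remaining pieces, each run on its own clock, generate a $\sigma$-field $\cF_Q$, which determines $N_Q$ and the endpoints of the excursions. The following facts are standard consequences of the strong Markov property and of the definitions.

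\begin{itemize}
\item[(E1)] Given $\cF_Q$, the excursions are independent. The one with endpoints $x\in\partial d$, $y\in\partial D$ has the law $\PP^{x,y}$ of Brownian motion from $x$ conditioned to leave $D$ at $y$. The same holds jointly for several cells with disjoint outer discs, given the pieces outside all their excursions.
\item[(E2)] If $Q'=(d',D')$ and $D'$ lies in the interior of $d$, then $\cF_Q\subset\cF_{Q'}$. If $g$ vanishes on $D'$, then $L(g)$ is $\cF_{Q'}$-measurable.
\end{itemize}

Let $G$ be the Green function of $\frac12\Delta$ in $D$, let $h_y$ be the Poisson kernel with pole $y$, and put $G^y(x,z)=G(x,z)h_y(z)/h_y(x)$. We use the same symbols for the associated integral operators. Kac's formulas read
\begin{equation}\label{kac}
\E^{x,y}L(g)=G^yg(x),\qquad \E^{x,y}L(g)^2=2\,G^y(g\,G^yg)(x).
\end{equation}
If $(x_i,y_i)$ are the endpoints of the excursions, then
\[
\Lambda_Q(z)=\sum_{i\le N_Q}G^{y_i}(x_i,z)
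\]
is the conditional expectation of the occupation density at $z\in d$, given $\cF_Q$. In the situation of (E2), the tower property and continuity in $z$ give
\begin{equation}\label{mart}
\E[\Lambda_{Q'}(z)\mid\cF_Q]=\Lambda_Q(z)\qquad\text{for $z$ in the interior of $d'$}.
\end{equation}
This identity also holds for the contribution of each excursion of $Q$ separately.

\subsection{Passing from one scale to the next}
For $\lambda>0$ let $\Phi_\lambda(u)=(1-e^{-\lambda u})/\lambda$, and let $\Phi_0(u)=u$.

Consider a cell $Q$ with radii $20r,30r$, and let $V$ be the concentric disc of radius $4r$. By Harnack's inequality and the gradient estimate for positive harmonic functions,
\begin{equation}\label{harnack}
\Lambda_Q\asymp N_Q\quad\text{and}\quad|\nabla\Lambda_Q|\le CN_Q/r\qquad\text{on }V.
\end{equation}
Let $Q'$ be a cell with radii $10r,15r$ centred in $V$, and let $V'$ be the disc of radius $2r$ concentric with $Q'$.

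\begin{lemma}\label{lem:step}
There is $c_0\in(0,1/2]$ such that the following holds for all $\lambda'\in[0,1]$ and $z,z'\in V\cap V'$.
\begin{enumerate}
\item[(a)] With $\lambda=\lambda'(1-c_0\lambda')$,
\[
\E[\Phi_{\lambda'}(\Lambda_{Q'}(z))\mid\cF_Q]\le(1-c_0\lambda')\,\Phi_\lambda(\Lambda_Q(z)).
\]
\item[(b)] Let either $U=\Phi_{\lambda'}(\Lambda_{Q'}(z))$ and $\varrho=1$, or $U=\Phi_{\lambda'}(\Lambda_{Q'}(z'))-\Phi_{\lambda'}(\Lambda_{Q'}(z))$ and $\varrho\ge|z-z'|/r$. Then, for $|s|\le c/\varrho$,
\[
\E\big[e^{s(U-\E[U\mid\cF_Q])}\mid\cF_Q\big]\le\exp\big(Cs^2\varrho^2\,\Phi_{\lambda'}(N_Q)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We condition on $\cF_Q$ and assume $N=N_Q\ge1$. From any point of $\partial d\cup\partial D'$, the conditioned motion reaches $\partial D$ without hitting $d'$ with probability at least $c$. Indeed this probability is a positive continuous function of parameters that range over a compact set. So the number of excursions of $Q'$ inside one excursion of $Q$ has a geometric tail, and it is zero with probability at least $c$.

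By \eqref{mart} and \eqref{harnack}, $\Lambda_{Q'}(z)$ is therefore a sum of $N$ independent variables $W_i\ge0$ with uniformly exponential tails, with $\PP(W_i=0)\ge c$, $\E W_i\asymp1$ and $\sum_i\E W_i=\Lambda_Q(z)$.

(a) The case $\lambda'=0$ is \eqref{mart}. For $\lambda'\in[0,1]$, the law of $W_i$ tilted by $e^{-\lambda'W_i}$ gives mass at least $c$ to $\{0\}$ and to a fixed compact subset of $(0,\infty)$. Its variance, which is the second derivative of $\log\E e^{-\lambda'W_i}$, is thus at least $c$. Hence
\[
\log\E e^{-\lambda'W_i}\ge-\lambda'(1-c_0\lambda')\E W_i
\]
for a small $c_0$. Summing over $i$ proves (a).

(b) We treat the second case, the first being simpler. We may take $\varrho=|z-z'|/r>0$. Put $u=\Lambda_{Q'}(z)$ and $v=(\Lambda_{Q'}(z')-u)/\varrho$. By \eqref{harnack}, both $(u,v)$ and its mean $(\bar u,\bar v)$ lie in the convex cone $\{|v|\le Cu,\ u+\varrho v\ge cu\}$. On this cone the function
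\[
\Psi(u,v)=\Phi_{\lambda'}(u+\varrho v)-\Phi_{\lambda'}(u)
\]
satisfies $|\nabla\Psi|\le C\varrho e^{-c\lambda'u}$.

Both $u$ and $v$ are sums of $N$ independent variables with exponential tails. By Bernstein's inequality, $|u-\bar u|+|v-\bar v|\le C(\sqrt{Nt}+t)$ with probability at least $1-4e^{-t}$. If $t\le cN$ with $c$ small, this forces $u\ge\bar u/2\ge cN$, so
\[
|U-\Psi(\bar u,\bar v)|\le C\varrho e^{-c\lambda'N}\sqrt{Nt}.
\]
If $t>cN$, the same difference is at most $C\varrho t$. Since $\Phi_{\lambda'}(N)\asymp\min(N,1/\lambda')$, in both cases
\[
|U-\Psi(\bar u,\bar v)|\le C\varrho\big(\sqrt{\Phi_{\lambda'}(N)\,t}+t\big).
\]
Thus $\|U-\E U\|_p\le C\varrho(\sqrt{\Phi_{\lambda'}(N)p}+p)$ for all $p\ge1$. Because $\Phi_{\lambda'}(N)\ge c$, these moment bounds imply (b); see \cite[Section 2.4]{BLM}.
\end{proof}

\subsection{Occupation times in a wide cell}
Let $k$ be a large integer, let $Q$ be the cell centred at $0$ with radii $k^{10}$ and $k^{20}$, and put $\kappa_k=\pi^{-1}\log k^{10}$. Write $\cE(g)=\int g\,Gg$.

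\begin{lemma}\label{lem:mom}
Let $g$ be supported in $\{|z|\le2\}$, with $\|g\|_1\le4$ and $\|g\|_\infty\le k^{61}$. Then $G|g|\le C\log k$ and, uniformly in $x\in\partial d$ and $y\in\partial D$,
\begin{align*}
\E^{x,y}L(g)&=\kappa_k\Big(\int g+O(k^{-10})\Big),\\
\E^{x,y}L(g)^2&=2\kappa_k\big(\cE(g)+O(k^{-10}\log k)\big),\\
\E^{x,y}\big(L(g)-\E^{x,y}L(g)\big)^4&\le C(\log k)^2\big(\|Gg\|_\infty+k^{-10}\big)^2 .
\end{align*}
\end{lemma}

\begin{proof}
In complex notation, with $R=k^{20}$,
\begin{equation}\label{green}
G(z,z')=\frac1\pi\log\frac{|R^2-\bar zz'|}{R\,|z-z'|}.
\end{equation}
This gives the bound on $G|g|$. The function $h_y$ is constant on $d$ up to a factor $1+O(k^{-10})$, and on $\{|z|\le2\}$ up to a factor $1+O(k^{-20})$. So for $|z|,|z'|\le2$ we have
\[
G^y(x,z)=\kappa_k(1+O(k^{-10})),\qquad G^y(z,z')=G(z,z')(1+O(k^{-20})).
\]
The first two formulas now follow from \eqref{kac}.

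By the strong Markov property, $G^y|g|$ is maximal on $\{|z|\le2\}$. Hence \eqref{kac} shows that, from any starting point in $D$, the second moment of $L(g)$ is at most
\[
m=C\log k\,(\|Gg\|_\infty+k^{-10}).
\]
The continuous martingale $M_t=\E^{x,y}[L(g)\mid B_s,\,s\le t]$ therefore has conditional expected remaining quadratic variation at most $m$ at all times. It follows that $\E\langle M\rangle_\infty^2\le2m^2$, and the Burkholder--Davis--Gundy inequality gives the last bound.
\end{proof}

\begin{lemma}\label{lem:shift}
Let $p,p'$ be probability densities on $\{|z|\le2\}$ that give mass at most $Ct$ to every disc of radius $t$. If they can be coupled at distance at most $\eta\le1/2$, then $\|Gp-Gp'\|_\infty\le C\eta\log(1/\eta)$.
\end{lemma}

\begin{proof}
If $|w-w'|\le\eta$ and $|w|,|w'|\le2$, then \eqref{green} gives
\[
|G(z,w)-G(z,w')|\le C\eta+\log\Big(1+\frac\eta{|z-w|}\Big)+\log\Big(1+\frac\eta{|z-w'|}\Big).
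\]
Integrate against the coupling, splitting the distances to $z$ dyadically.
\end{proof}

\subsection{Coding Lipschitz functions}
Let $\cL$ be the set of $1$-Lipschitz functions $f:[0,1]\to[-1,1]$. Each $f\in\cL$ is an affine function plus $\sum_Ic_I\tau_I$. Here $I$ ranges over the dyadic intervals, $\tau_I$ is the tent of height one over $I$, and $c_I$ is $f(x_I)$ minus the mean of $f$ at the endpoints of $I$. Define $\beta_l\ge0$ by
\[
\beta_l^2=2^l\sum_{|I|=2^{-l}}c_I^2 .
\]
Then $2\beta_l$ is the $L^2$ norm of the $l$-th Haar layer of $f'$. Consequently
\begin{equation}\label{haar}
\sum_{l\ge0}\beta_l^2\le\frac14,\qquad\text{and}\qquad\sum_{l\ge m}\beta_l^2\le\omega_f(2^{-m})^2\quad\text{if $f$ is }C^1 .
\end{equation}

\begin{lemma}\label{lem:code}
To each $f\in\cL$ and $j\ge0$ one can attach a function $f^j$ with $\|f^j-f\|_\infty\le2^{-j}$ and an integer $n_j\in[0,j+1]$, nondecreasing in $j$, with the following properties. Put $\theta_j=2^{n_j-j}$.
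\begin{enumerate}
\item[(a)] For given $j$ and $n$, the functions $f\in\cL$ with $n_j\le n$ give rise to at most $\exp(C2^n)$ different functions $f^j$.
\item[(b)] $\theta_j\ge c2^{-j/16}$, and $\theta_l\le2\cdot2^{(l-j)/15}\theta_j$ for $l\ge j$.
\item[(c)] $\sum_{j\ge m}\theta_j^2\le C\sum_{l\ge m/4}\beta_l^2+C2^{-m/32}$ for all $m\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let
\[
\tilde\beta_l=2^{-l/16}+\sup_i2^{-|i-l|/16}\beta_i\le\tfrac32,\qquad s_l=l-\log_2\tilde\beta_l .
\]
The increments of $(s_l)$ lie in $[15/16,17/16]$, and $s_0\le0$. Put $n_j=\min\{l:s_l\ge j\}$. Then
\[
\tfrac{16}{17}j\le n_j\le j+1,\qquad\tilde\beta_{n_j}\le\theta_j\le4\tilde\beta_{n_j},\qquad n_l-n_j\le\tfrac{16}{15}(l-j)+1,
\]
and each integer equals $n_j$ for at most two values of $j$. This proves (b). It also proves (c), since $\tilde\beta_n^2\le2\cdot2^{-n/8}+2\sum_i2^{-|i-n|/8}\beta_i^2$.

Fix $j$ and write $n=n_j$. To define $f^j$, round $f(0)$ and $f(1)$ to multiples of $2^{-j-1}$. For $|I|=2^{-l}$, round $c_I$ towards zero to a multiple of
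\[
q_l=\tfrac1{100}\,2^{-j-|l-n|/16}.
\]
Since $\sum_lq_l\le2^{-j-1}$, we have $\|f^j-f\|_\infty\le2^{-j}$.

The rounded coefficients of level $l$, divided by $q_l$, form a vector in $\Z^{2^l}$. Its mean square is at most $(2^{-l}\beta_l/q_l)^2$. Since $\beta_l\le2^{|l-n|/16}\,2^{n-j}$, this is at most
\[
t_l=10^4\cdot2^{2(n-l)+|l-n|/4}.
\]
The number of vectors of $\Z^p$ with mean square at most $t$ is bounded by $e^{stp}(\sum_{i\in\Z}e^{-si^2})^p$ for every $s>0$. Taking $s=1/t$ if $t\ge1$, and $s=\log(e/t)$ otherwise, we bound it by $\exp(Cp\min(t^{1/4},t^{3/4}))$. Finally
\[
\sum_{l\le n}2^lt_l^{1/4}+\sum_{l>n}2^lt_l^{3/4}\le C2^n,
\]
and the endpoints contribute a factor $C4^j\le\exp(C2^n)$. Summing over the possible values of $n_j$ gives (a).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{Smooth boundaries: proof of (i)}\label{sec:upper}

In this subsection $B$ starts outside the disc of radius $50$ about the origin, and is stopped on leaving a larger disc.

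Let $f\in\cL$. To a dyadic interval $I\subset[0,1]$ of length $r=2^{-j}$ attach the cell $Q_I$ with radii $20r,30r$ and centre $(x_I,y_I)$, where $y_I$ is a multiple of $r$ nearest to $f^j(x_I)$. The concentric disc $V_I$ of radius $4r$ contains the points $(x,f(x))$ and $(x,f^l(x))$ for $x\in I$ and $l\ge j$. It also contains the centres of the cells of the two halves of $I$. So Lemma \ref{lem:step} applies to $Q_I$ and each of these cells. We write $Q_j(x)=Q_I$ for $x\in I$, and we let $N_*$ be the maximum of $N_Q$ over the finitely many possible cells $Q_{[0,1]}$.

Fix a large integer $K$ and $\lambda_K\in\{0,1\}$. For $j<K$ put
\[
\lambda_j=\lambda_{j+1}(1-c_0\lambda_{j+1}),\qquad\mu_j=\prod_{i=j+1}^K(1-c_0\lambda_i),
\]
and let $\mu_K=1$. If $\lambda_K=0$, then $\mu_j=1$. If $\lambda_K=1$, then $\mu_j=\lambda_j\asymp1/(K-j+1)$. Define
\[
H_j=\int_0^1\Phi_{\lambda_j}\big(\Lambda_{Q_j(x)}(x,f(x))\big)\,dx,\qquad\theta_j^*=\sup_{l\ge j}\theta_l .
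\]

\begin{proposition}\label{prop:upper}
With probability at least $1-K^{-30}$, every $f\in\cL$ satisfies
\[
H_K\le C\Big[\mu_0N_*+\Big(\sum_{j<K}\sqrt{\mu_j\theta_j}\Big)^2+\log K\sum_{j<K}\mu_j\theta_j^*\Big].
\]
\end{proposition}

\begin{proof}
Fix $j<K$ and let $m=j+\lceil2\log_2K\rceil$. For a function $g$, let $H_j(g)$ and $H_{j+1}(g)$ be the integrals above with $(x,g(x))$ in place of $(x,f(x))$, the cells being still those of $f$. By \eqref{harnack} and the concavity of $\Phi_\lambda$,
\begin{equation}\label{rem}
H_{j+1}\le(1+CK^{-2})H_{j+1}(f^m),\qquad H_j(f^m)\le(1+CK^{-2})H_j .
\end{equation}
For deterministic cells and deterministic $g$, put
\[
U_x(g)=\Phi_{\lambda_{j+1}}\big(\Lambda_{Q_{j+1}(x)}(x,g(x))\big),\qquad
\Xi(g)=\int_0^1\big(U_x(g)-\E[U_x(g)\mid\cF_{Q_j(x)}]\big)\,dx .
\]
Only finitely many cells and functions $f^l$, $l\le m$, occur, so these definitions make sense simultaneously for all $f$. By Lemma \ref{lem:step}(a),
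\begin{equation}\label{drift}
H_{j+1}(f^m)\le(1-c_0\lambda_{j+1})H_j(f^m)+\Xi(f^m).
\end{equation}
Write $\Xi(f^m)=\sum_{l=j}^{m-1}\Xi_l$, where $\Xi_j=\Xi(f^{j+1})$ and $\Xi_l=\Xi(f^{l+1})-\Xi(f^l)$ for $l>j$. The term $\Xi_l$ depends on $f$ only through the quadruple $(f^j,f^{j+1},f^l,f^{l+1})$.

Fix such a quadruple. Then $2^j\Xi_l$ is a sum, over the intervals $I$ of length $2^{-j}$, of averages over $x\in I$. By Jensen's inequality, each average obeys the bound of Lemma \ref{lem:step}(b) with $\varrho=C2^{j-l}$. Split the intervals into $64$ classes according to their position modulo $64$. Within a class the outer discs are disjoint, so by (E1) the terms are conditionally independent, and the counts $N_{Q_I}$ are measurable for the conditioning. Chernoff's bound shows that, outside an event of probability $64e^{-t}$,
\[
2^j\Xi_l\le C2^{j-l}\Big[\Big(t\sum_I\Phi_{\lambda_{j+1}}(N_{Q_I})\Big)^{1/2}+t\Big].
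\]
By \eqref{harnack}, the last sum is at most $C2^jH_j$ for every $f$ having this quadruple.

By Lemma \ref{lem:code}(a), at most $\exp(C2^n)$ quadruples come from functions with $n_{l+1}\le n$. Take $t=C(2^n+\log K)$, and a union bound over these quadruples and over the $O(K^3)$ triples $(j,l,n)$. With probability at least $1-K^{-30}$ we obtain, for all $f$, $j$ and $l$,
\[
\Xi_l\le C2^{j-l}\big(\sqrt{H_j\,t_{j,l}}+t_{j,l}\big),\qquad t_{j,l}=2^{l-j}\theta_{l+1}+2^{-j}\log K .
\]
Summing over $l$ with the help of Lemma \ref{lem:code}(b) gives
\[
\Xi(f^m)\le C\sqrt{H_j}\,\big(\sqrt{\theta_j}+\sqrt{2^{-j}\log K}\big)+C\theta_j^*\log K .
\]

Put $P_j=\mu_jH_j$ and $a_j=\sqrt{\mu_j\theta_j}+\sqrt{\mu_j2^{-j}\log K}$. Multiply \eqref{drift} by $\mu_{j+1}$, and use \eqref{rem} and $\mu_{j+1}\le2\mu_j$. This yields
\[
P_{j+1}\le(1+CK^{-2})\big(P_j+Ca_j\sqrt{P_j}+C\mu_j\theta_j^*\log K\big).
\]
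Hence $P=\max_{j\le K}P_j$ satisfies $P\le C(P_0+\sqrt P\sum_ja_j+\log K\sum_j\mu_j\theta_j^*)$, and so
\[
P\le C\Big[P_0+\Big(\sum_ja_j\Big)^2+\log K\sum_j\mu_j\theta_j^*\Big].
\]
We have $P_0\le C\mu_0N_*$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:code}(b),
\[
\Big(\sum_j\sqrt{\mu_j2^{-j}}\Big)^2\le C\sum_j\mu_j2^{-j/2}\le C\sum_j\mu_j\theta_j^* .
\]
The proposition follows.
\end{proof}

We now take $\lambda_K=1$. By the Borel--Cantelli lemma, the conclusion of Proposition \ref{prop:upper} holds almost surely for all large $K$. Let $f\in\cL$ be $C^1$ with $\omega_f(r)=o((\log1/r)^{-1/2})$. By \eqref{haar} and Lemma \ref{lem:code}(c),
\[
\sum_{j\ge m}\theta_j^2=o(1/m).
\]
In particular $\theta_j^*=O((j+1)^{-1/2})$, so the first and third terms in the proposition tend to zero. For the second term, H\"older's inequality gives
\[
\sum_{K/2\le j<K}\sqrt{\mu_j\theta_j}\le C\Big(\sum_{j\ge K/2}\theta_j^2\Big)^{1/4}\Big(\sum_{i=1}^Ki^{-2/3}\Big)^{3/4}=o(1).
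\]
It also gives $\sum_{m\le j<2m}\sqrt{\theta_j}=o(\sqrt m)$. Summing over dyadic $m$, we see that the indices $j<K/2$ contribute $K^{-1/2}\,o(\sqrt K)$. Thus $H_K\to0$.

If $(x,f(x))$ lies on the path, then $N_{Q_K(x)}\ge1$, and the integrand of $H_K$ at $x$ is at least $c$. Hence the set of such $x$ has measure zero, and $\Gamma_f$ meets the stopped path in a set of zero length.

Finally, let $f$ be as in Theorem \ref{main}(i), and fix a countable dense family of similarities of the plane. Each point of $\Gamma_f$ other than the starting point of $B$ has a neighbourhood in $\Gamma_f$ with the following property. Some similarity of the family maps it into the graph of an element of $\cL$ with the same decay of the modulus, and maps the starting point outside the disc of radius $50$. We apply the above to each similarity and to a sequence of stopping discs exhausting the plane. This proves (i).

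\subsection{An exceptional boundary: proof of (ii)}

Part (ii) is the case $\alpha=1$ of the following statement. Its last assertion will be used for Theorem \ref{main2}.

\begin{proposition}\label{prop:lower}
Let $\alpha\in(1/2,1]$. Almost surely there is $f\in C^1(\R)$ with $|f'|\le1$ and
\[
\omega_f(r)=O\big((\log\tfrac1r)^{1/2-\alpha}(\log\log\tfrac1r)^6\big)
\]
such that $\cH^1(\Gamma_f\cap B[0,1])>0$ and
\[
\liminf_{\e\to0}\frac{|\{t\le1:|B^2_t-f(B^1_t)|\le\e\}|}{\e(\log1/\e)^{2-\alpha}}>0 .
\]
\end{proposition}

In the proof, $k_0$ is a large integer. The constants $c,C$ may depend on $\alpha$ but not on $k_0$.

\subsubsection{Construction of the curve}
For $k\ge k_0$ put
\[
\delta_k=k^{-\alpha}(\log k)^4,\qquad\eta_k=k^{1/2-\alpha}(\log k)^5,\qquad r_{k_0}=1,\qquad r_{k+1}=k^{-30}r_k .
\]
There is one interval of generation $k_0$, of length $1$ and centred at $2k_0^{20}$. Each interval of generation $k$ is divided into $k^{30}$ children of length $r_{k+1}$. We stop $B$ on leaving the disc of radius $4k_0^{20}$ about the origin.

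Fix a smooth $\varphi:\R\to[0,1]$, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. For $I$ of generation $k$, let $\varphi_I(x)=\delta_kr_k\varphi((x-x_I)/r_k)$. We define
\[
f_{k_0}=0,\qquad f_{k+1}=f_k+\sum_{I\text{ of generation }k}\sigma_I\varphi_I ,
\]
with coefficients $\sigma_I\in\{-1,0,1\}$ chosen as follows.

Let $\mathcal J=\{2^nk_0:n\ge0\}$. An interval $I$ of generation $k$ is \emph{active} if all its ancestors are active and
\[
\sup_I|f_k'-f_j'|\le\eta_j\qquad\text{for all $j\in\mathcal J$ with }j\le k .
\]
If $I$ is not active, we set $\sigma_I=0$. In either case, let $Q_I$ be the cell centred at $(x_I,f_k(x_I))$ with radii $k^{10}r_k$ and $k^{20}r_k$, and put $X_I=\kappa_kN_{Q_I}$.

Suppose that $I$ is active. The two candidates $f_k\pm\varphi_I$ are $1$-Lipschitz on $I$, because $\eta_{k_0}+C\delta_{k_0}\le1$. For a child $J$ of $I$, let $Q_J^\pm$ and $X_J^\pm$ be the values that $Q_J$ and $X_J$ take if $\sigma_I=\pm1$. The outer radius of these cells is
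\[
b=(k+1)^{20}r_{k+1}\le2k^{-10}r_k .
\]
Let $u_J^\pm$ be the uniform probability density on the disc of radius $r_{k+1}$ concentric with $Q_J^\pm$. Let $p^\pm$ be the average of the $u_J^\pm$ over the children $J$, and let $q^\pm$ be the translate of $p^\pm$ by the vector $(0,\pm2b)$. We set
\[
\sigma_I=1\quad\text{if }L(q^+)\ge L(q^-),\qquad\sigma_I=-1\quad\text{otherwise}.
\]

The reason for the translation is that $q^+$ and $q^-$ are supported at distance at least $\sqrt2\,b-r_{k+1}>b$ from both candidate graphs over $I$. By (E2),
\begin{equation}\label{fresh}
\sigma_I\text{ is measurable with respect to each of the $\sigma$-fields }\cF_{Q_J^+}\text{ and }\cF_{Q_J^-}.
\end{equation}
Once the coefficients of the ancestors of $I$ are specified, the restriction of $f_k$ to $I$, the activity of $I$ and the cell $Q_I$ are deterministic. By \eqref{fresh}, (E2) and induction, the event that the ancestors have the specified coefficients belongs to the $\sigma$-field of this deterministic cell. So (E1) applies to $Q_I$ conditionally on all the choices that led to it.

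\subsubsection{Regularity of the curve}
By the definition of activity, $\|f_k'-f_j'\|_\infty\le\eta_j+C\delta_j$ for all $j\in\mathcal J$ and $k\ge j$. Hence $f_k$ converges in $C^1$ to a function $f$ with $|f'|\le1$.

If $r_{k+1}<r\le r_k$, choose $j\in\mathcal J$ with $j\le k<2j$. Then
\[
\omega_f(r)\le C\eta_j+r_k\|f_j''\|_\infty\le C\eta_k .
\]
Since $\log(1/r)\asymp k\log k$ for large $k$, this is the modulus stated in Proposition \ref{prop:lower}.

Next we show that few points lie in an inactive interval. Fix the path, and put $\psi_i=f_{i+1}'-f_i'$. Let $\bar\psi_i$ be obtained by averaging $\psi_i$ over each interval of generation $i+1$. Under Lebesgue measure on the initial interval, the $\bar\psi_i$ are martingale differences, with $|\bar\psi_i|\le C\delta_i$ and $|\psi_i-\bar\psi_i|\le C\delta_ii^{-30}$. If $x$ lies in an inactive interval, then $\sup_k|\sum_{j\le i<k}\bar\psi_i(x)|\ge\eta_j/2$ for some $j\in\mathcal J$. By Doob's inequality, the set of such $x$ has measure at most
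\begin{equation}\label{frozen}
C\sum_{j\in\mathcal J}\eta_j^{-2}\sum_{i\ge j}\delta_i^2\le C\sum_{j\in\mathcal J}(\log j)^{-2}\le\frac C{\log k_0}.
\end{equation}

\subsubsection{The gain at one scale}
Let $I$ be an active interval of generation $k$, the coefficients of its ancestors being specified. Write $X=X_I$, $\delta=\delta_k$ and $\sigma=\sigma_I$, and let $\E_I$ denote expectation given $\cF_{Q_I}$.

\begin{lemma}\label{lem:gain}
On the event $\{(\log k)^3\le X\le k^3\}$,
\[
k^{-30}\sum_J\E_I[X_J^\sigma]\ge X+c\sqrt{\delta X},\qquad\E_I\big[(X_J^\pm-X)^2\big]\le CX\log k,
\]
where the sum is over the children of $I$ and the second bound holds for each child.
\end{lemma}

\begin{proof}
If $g$ is a density, $L(g)$ is invariant under Brownian scaling. So we may assume that $r_k=1$ and that $Q_I$ is centred at $0$. Lemma \ref{lem:mom} then applies to each of the $X/\kappa_k$ independent excursions of $Q_I$. The densities $p^\pm$ and $q^\pm$ give mass at most $Ct$ to any disc of radius $t$. By Lemma \ref{lem:shift},
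\begin{equation}\label{pot}
\|G(q^+-q^-)\|_\infty\le C\delta\log k,\qquad\|G(p^\pm-q^\pm)\|_\infty\le Ck^{-10}\log k .
\end{equation}

We first bound from below the fluctuations of $S=L(q^+-q^-)$. Take
\[
\psi(x,y)=\chi(x)\Big(1-\frac{|y-f_k(x)-\delta|}\delta\Big)_+,
\]
where $\chi\ge0$ is a fixed smooth function supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$. Then $\int\psi q^+\ge c$, $\int\psi q^-=0$ and $\int|\nabla\psi|^2\le C/\delta$. The Cauchy--Schwarz inequality for the Dirichlet form reads $(\int\psi g)^2\le\frac12\cE(g)\int|\nabla\psi|^2$. It gives $\cE(q^+-q^-)\ge c\delta$.

By Lemma \ref{lem:mom}, the conditional variance $v$ of $S$ is therefore at least $c\delta X$. By the same lemma and \eqref{pot},
\[
\E_I(S-\E_IS)^4\le3v^2+C\frac X{\kappa_k}\delta^2(\log k)^4\le Cv^2,
\]
where we used $X\ge(\log k)^3$. H\"older's inequality now gives
\[
\E_I|S|\ge\tfrac12\E_I|S-\E_IS|\ge c\sqrt{\delta X}.
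\]

Let $S'=L(p^+-p^-)$. By Lemma \ref{lem:mom} and \eqref{pot}, $S'-S$ has conditional mean $O(Xk^{-10})$ and conditional variance $O(Xk^{-10}\log k)$. Since $X\le k^3$, we get $\E_I|S'-S|\le Ck^{-3}$. As $\sigma S=|S|$,
\[
\E_IL(p^\sigma)=\tfrac12\E_I\big[L(p^+)+L(p^-)\big]+\tfrac12\E_I[\sigma S']\ge X+c\sqrt{\delta X}-Ck^{-3}.
\]

Applied at generation $k+1$, Lemma \ref{lem:mom} gives
\begin{equation}\label{child}
\E\big[L(u_J^\pm)\mid\cF_{Q_J^\pm}\big]=X_J^\pm\big(1+O(k^{-10})\big).
\end{equation}
Because of \eqref{fresh}, we may multiply \eqref{child} by $\mathbf 1_{\{\sigma=\pm1\}}$, apply $\E_I$, and sum over the two signs and over $J$. This yields
\[
k^{-30}\sum_J\E_I[X_J^\sigma]\ge(1-Ck^{-10})\,\E_IL(p^\sigma).
\]
The first claim follows, since $\sqrt{\delta X}\ge k^{-1/2}$ dominates the error terms.

Finally, by Lemma \ref{lem:mom}, $L(u_J^\pm)$ has conditional mean $X(1+O(k^{-10}))$ and conditional variance at most $CX\log k$. The second claim follows from \eqref{child} and Jensen's inequality.
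\end{proof}

\subsubsection{Survival of a typical point}
We work conditionally on the event that the initial interval $I$ has $X_I\in[k_0^2\delta_{k_0},2k_0^2\delta_{k_0}]$. This event belongs to $\cF_{Q_I}$ and has positive probability.

Let $\xi$ be uniform on the initial interval and independent of $B$. Let $I_k$ be the interval of generation $k$ containing $\xi$, and put $X_k=X_{I_k}$. Let $\cG_k$ be the $\sigma$-field that reveals $I_k$, the coefficients of its ancestors, and the $\sigma$-field $\cF_Q$ of the cell that they determine. By (E2), $(\cG_k)$ is a filtration. Given $\cG_k$, the interval $I_{k+1}$ is a uniform child of $I_k$, independent of $B$.

Let $k_*$ be the first $k$ such that $I_k$ is inactive or $X_k\notin[k(\log k)^{7/2},k^3]$. Put $Y_k=\sqrt{X_k}$. We have
\[
Y_{k+1}-Y_k=\frac{X_{k+1}-X_k}{2Y_k}-\frac{(Y_{k+1}-Y_k)^2}{2Y_k},\qquad|Y_{k+1}-Y_k|\le\frac{|X_{k+1}-X_k|}{Y_k}.
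\]
So Lemma \ref{lem:gain} shows that, on $\{k<k_*\}$,
\[
\E[(Y_{k+1}-Y_k)^2\mid\cG_k]\le C\log k,\qquad
c\sqrt{\delta_k}\le\E[Y_{k+1}-Y_k\mid\cG_k]\le C\sqrt{\log k}.
\]
For the lower bound we used that $(\log k)/Y_k=o(\sqrt{\delta_k})$.

Let $M_k$ be the martingale part of $Y_{k\wedge k_*}$, with $M_{k_0}=0$. By the H\'ajek--R\'enyi maximal inequality,
\[
\PP\big(|M_k|>\sqrt k(\log k)^{3/2}\text{ for some }k\big)\le C\sum_{k\ge k_0}\frac1{k(\log k)^2}\le\frac C{\log k_0}.
\]
Outside this event, for all finite $k\le k_*$,
\[
Y_k\ge k_0\sqrt{\delta_{k_0}}+c(k-k_0)\sqrt{\delta_k}-\sqrt k(\log k)^{3/2}\ge c\,k\sqrt{\delta_k},
\]
because $k\sqrt{\delta_k}\ge\sqrt k(\log k)^2$. Similarly $Y_k\le Ck\sqrt{\log k}$. For large $k_0$ these bounds keep $X_k$ inside $[k(\log k)^{7/2},k^3]$, so $k_*$ can be finite only through inactivity. By \eqref{frozen}, with probability at least $1-C/\log k_0$,
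\begin{equation}\label{survive}
k_*=\infty\qquad\text{and}\qquad X_k\ge ck^2\delta_k\quad\text{for all }k\ge k_0 .
\end{equation}

We add one requirement. For $k<k_*$ and a power of two $\e\in[r_{k+1},r_k]$, let $g^\pm$ be the uniform probability densities on the two tubes
\[
\{(x,y):x\in I_k,\ |y-f_k(x)\mp\varphi_{I_k}(x)|\le\e\}.
\]
Lemma \ref{lem:mom} and Chebyshev's inequality give $\PP(L(g^\pm)<X_k/2\mid\cG_k)\le C(\log k)/X_k$. There are $O(\log k)$ values of $\e$ for each $k$. Hence, outside an event of probability $C\sum_{k\ge k_0}k^{-1}(\log k)^{-3/2}$,
\begin{equation}\label{tube}
L(g^\pm)\ge X_k/2\qquad\text{for both signs, all $k<k_*$ and all such }\e .
\end{equation}

Call $x$ \emph{good} if \eqref{survive} and \eqref{tube} hold when $\xi=x$. Fix $k_0$ so large that $\xi$ is good with conditional probability at least $3/4$. Then, with positive probability, the good points form a set of measure at least $1/2$. Suppose that this happens.

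If $x$ is good, the path enters the inner disc of $Q_{I_k}$ for every $k$. These discs shrink to $(x,f(x))$, and the stopped path is compact, so it contains this point. Thus $\Gamma_f$ meets the path in a set of length at least $1/2$.

Moreover $\|f-f_{k+1}\|_\infty\le r_{k+1}$. So by \eqref{tube}, for $\e$ as above, the time spent at vertical distance at most $2\e$ from $\Gamma_f$, over an interval $I$ of generation $k$ that contains a good point, is at least $\e r_kX_I$. These intervals have total length at least $1/2$. For small $\e$, the total time is therefore at least
\[
c\,\e k^2\delta_k\ge c\,\e(\log1/\e)^{2-\alpha}.
\]

It remains to pass from positive probability to probability one. Apply the construction to the Brownian motions $2^nB_{4^{-n}t}$, $n\ge1$. It succeeds with the same positive probability for each $n$. The event that it succeeds for infinitely many $n$ thus has positive probability, and it depends only on the germ of $B$ at time $0$. By Blumenthal's law it has probability one. For large $n$ the piece of path that is used is part of $B[0,1]$, and scaling back preserves all the stated properties. This proves Proposition \ref{prop:lower} and completes the proof of Theorem \ref{main}. \qed

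\section{Proof of Theorem \ref{main2}: maximal sojourn time}\label{sec:main2}

Put
\[
\Sigma(\e)=\sup\big\{|\{t\le1:|B^2_t-f(B^1_t)|\le\e\}|:\ f\text{ is $1$-Lipschitz}\big\}.
\]
The family of $1$-Lipschitz graphs is invariant under translations and dilations. So $S_\gamma(T)$ is stochastically smaller than $T\,\Sigma(T^{\gamma-1/2})$. Restricting to times in $[T/2,T]$ shows that it is stochastically larger than $\frac T2\Sigma((T/2)^{\gamma-1/2})$. The lower bound in Theorem \ref{main2} now follows from Proposition \ref{prop:lower}, by letting $\alpha$ decrease to $1/2$.

It remains to show that $\Sigma(\e)/(\e(\log1/\e)^{3/2})$ is bounded in probability as $\e\to0$. Fix a large $R$ and stop $B$ on leaving the disc of radius $2R$. It suffices to bound the time spent in the part of the tube that lies in the disc of radius $R$. Constants may now depend on $R$. Let
\[
K=\lceil\log_2(1/\e)\rceil,\qquad m=\lceil10\log_2K\rceil,\qquad s=2^{-m}.
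\]

We start with crude bounds for cells with radii $20r,30r$ centred in the disc of radius $R+1$. They hold wherever $B$ starts. After each excursion, the path is stopped before returning to the inner disc with probability at least $c/\log(1/r)$. The durations of the excursions, divided by $r^2$, have uniformly exponential tails given the past. By a union bound, the following statements hold with probability tending to one.
\begin{itemize}
\item Every cell with $r=s$, centred on $\frac s2\Z^2$, has $N_Q\le(\log K)^3$.
\item Every cell with $r=2^{-K}$, centred on $2^{-K-1}\Z^2$, has $N_Q\le K^3$, and its inner disc is occupied for a time at most $C4^{-K}(N_Q+K)$.
\end{itemize}

Over a column $[is,(i+1)s]$, a $1$-Lipschitz graph stays in a tile $(is,js)+s([0,1]\times[-1,1])$ for some $j\in\Z$. There are $O(K^{20})$ relevant tiles. To each of them with $|(is,js)|>50s$ we apply Proposition \ref{prop:upper}, after scaling, with $K-m$ generations and all $\lambda_j=0$. All these applications succeed with probability $1-O(K^{-10})$.

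By \eqref{haar} and Lemma \ref{lem:code}(c), $\sum_j\theta_j^2\le C$. So $\sum_{j<K}\sqrt{\theta_j}\le CK^{3/4}$ by H\"older's inequality. In each of these tiles, and for all curves,
\[
H_{K-m}\le C\big((\log K)^3+K^{3/2}+K\log K\big)\le CK^{3/2}.
\]
The part of the tube over the column is covered by the inner discs of the $s2^K$ cells of the last generation. By \eqref{harnack}, their excursion counts add up to at most $Cs2^KH_{K-m}$. The time spent in this part of the tube is thus at most $Cs2^{-K}K^{3/2}$.

There remain $O(1)$ tiles near the origin. For each of them, the crude bounds show that the corresponding time is at most $Cs2^{-K}K^3\le C2^{-K}$. Adding the contributions of the $O(1/s)$ columns gives a total of at most $C\e K^{3/2}$, as required. \qed

\section{Concluding remark}

Theorem \ref{main} identifies the critical modulus of the tangent up to a power of $\log\log(1/r)$, and it leaves the case $\omega_f(r)\asymp(\log1/r)^{-1/2}$ undecided. It also does not say whether the planar Brownian path contains an entire rectifiable arc. Our construction gives up the points where the number of excursions becomes small, and it provides no short connection across the resulting gaps.

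\end{document}
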